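\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\pen}{pen}
\DeclareMathOperator{\rej}{rej}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Var}{Var}

\title{Four queries suffice for a PCP with perfect completeness\\ and soundness below $\frac12$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every language in $\mathsf{NP}$ has a PCP verifier that reads four bits non-adaptively, has perfect completeness, and has soundness $\frac12-\gamma$, for an absolute constant $\gamma>0$. Equivalently, satisfiable instances of Boolean MAX 4-CSP are $\mathsf{NP}$-hard to distinguish from instances of value at most $\frac12-\gamma$. The best previous soundness for four queries was $\frac12+\eps$, due to Guruswami, Lewin, Sudan and Trevisan (1998). Three non-adaptive queries cannot give soundness $\frac12$ unless $\mathsf P=\mathsf{NP}$, so four is the exact non-adaptive query complexity of the PCP theorem in its standard form.

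The result is unconditional, but $\gamma$ is tiny. Assuming the Unique Games Conjecture, and allowing completeness $1-\eps$, we obtain soundness $\frac5{12}+\eps$ with four queries.
\end{abstract}

\section{Introduction}

The PCP theorem \cite{AS98,ALMSS98} states that membership in any $\mathsf{NP}$ language can be checked by a verifier that tosses $O(\log n)$ coins and reads a constant number of bits of a proof. In the standard formulation, a true statement has a proof that is always accepted, while any proof of a false statement is accepted with probability at most $\frac12$. How many bits must such a verifier read?

Bellare, Goldreich and Sudan \cite{BGS98} showed that eleven bits suffice. H{\aa}stad \cite{H01} constructed a verifier that reads three bits, but it has completeness $1-\eps$ and soundness $\frac12+\eps$. Guruswami, Lewin, Sudan and Trevisan \cite{GLST98} obtained perfect completeness and soundness $\frac12+\eps$ with three adaptive queries, or with four non-adaptive ones. To our knowledge, all earlier verifiers with perfect completeness and soundness at most $\frac12$ read at least five bits (see \cite{GLST98,G99,HK05}).

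With three queries, $\frac12$ is a real barrier. Zwick's algorithms \cite{Z98} show that three queries, even adaptive ones, cannot give soundness below $\frac12$ unless $\mathsf P=\mathsf{NP}$. Our main result is that a fourth query breaks this barrier.

\subsection{Variants of the problem}

All verifiers in this paper run in polynomial time, toss $O(\log n)$ coins and read a binary proof. A verifier has \emph{completeness} $c$ if every true statement has a proof accepted with probability at least~$c$. It has \emph{soundness} $s$ if no proof of a false statement is accepted with probability greater than~$s$. Here $c$ and $s$ are constants. The verifier is \emph{non-adaptive} if it chooses all its queries before reading any answer.

An instance of MAX $k$-CSP is a probability distribution over constraints, each on at most $k$ Boolean variables. Its \emph{value} is the largest probability with which an assignment satisfies a random constraint. Non-adaptive $k$-query verifiers correspond to reductions to MAX $k$-CSP in the usual way.

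\subsection{Approximation algorithms and hardness results}

Trevisan \cite{T00} gave the first approximation ratio above $\frac12$ for satisfiable instances of MAX 3-CSP. Zwick \cite{Z98} improved the ratio to $\frac58$, and H{\aa}stad \cite{H14} showed that this is optimal. For satisfiable instances of MAX 4-CSP, the verifier of \cite{GLST98} excludes ratios above $\frac12$. It leaves open whether there is a $\frac12$-approximation algorithm.

Braverman, Khot, Lifshitz and Minzer \cite{BKLM21} gave a general method for proving hardness on satisfiable instances, assuming the Rich 2-to-1 Conjecture. Hardness of 4-to-1 and 2-to-1 games with perfect completeness, and a proof of Khot's Unique Games Conjecture (UGC) \cite{K02a}, were announced recently \cite{FMW26,OAI26}. Our main theorem uses none of these conjectures or results.

\subsection{Our results}

\begin{theorem}\label{thm:main}
There is a constant $\gamma>0$ such that it is $\mathsf{NP}$-hard to distinguish satisfiable instances of MAX $4$-CSP from instances of value at most $\frac12-\gamma$. Consequently, every language in $\mathsf{NP}$ has a non-adaptive four-query verifier with perfect completeness and soundness below $\frac12$.
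\end{theorem}

Together with the algorithms of \cite{Z98}, this gives the following.

\begin{corollary}
Assume that $\mathsf P\ne\mathsf{NP}$, and consider verifiers for 3-SAT with perfect completeness. The least number of non-adaptive queries that gives soundness $\frac12$ is four. The least number of queries, adaptive or not, that gives soundness below $\frac12$ is also four.
\end{corollary}

The constant $\gamma$ given by our proof is extremely small. A much simpler argument gives a substantial gap if we assume UGC and give up perfect completeness.

\begin{theorem}\label{thm:ugc}
Assuming UGC, for every $\eps>0$ it is $\mathsf{NP}$-hard to distinguish instances of MAX $4$-CSP of value at least $1-\eps$ from instances of value at most $\frac5{12}+\eps$.
\end{theorem}

The verifier of Theorem~\ref{thm:main} mixes two tests. The first reads three bits, checks a Horn clause on them, and asks a fourth bit to predict whether the three are equal. On a false statement the prediction is no better than a coin toss. This test therefore accepts with probability about $\frac12$ minus a penalty for violated Horn clauses. The Horn clauses encode a second copy of the statement, and a proof can avoid the penalty only by making about two thirds of certain tables almost constant. The second test, which is run with small probability, rejects such tables.

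We use long codes and folding \cite{BGS98}, H{\aa}stad's Fourier decoding \cite{H01}, biased long codes \cite{DS05} and layered games \cite{DGKR05}. As in \cite{K02b,W13,H14}, smoothness makes the analysis independent of the degree of the projections. Couplings with prescribed marginals across 2-to-1 constraints appear in \cite{DMR09}.

\subsection{Organization of the paper}

Section~\ref{S-LC} recalls Smooth Label Cover. Section~\ref{S-con} describes the verifier, and Section~\ref{S-sound} bounds its soundness. Section~\ref{S-UGC} proves Theorem~\ref{thm:ugc}. Three analytic lemmas are proved in Appendix~\ref{A}.

\section{Smooth Label Cover}\label{S-LC}

A \emph{game} consists of a bipartite multigraph, finite label sets $R$ and $L$ with $|R|>|L|$, and a surjection $\pi_e:R\to L$ for every edge $e=(v,u)$. Left vertices $v$ receive labels $\ell_v\in R$, and right vertices $u$ receive labels $\ell_u\in L$. The \emph{value} of the game is the largest fraction of edges on which a labeling satisfies $\pi_e(\ell_v)=\ell_u$. A random vertex always means an endpoint of a uniformly random edge. The game is \emph{$\xi$-smooth} if
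\[
\Pr_e[\pi_e(\ell)=\pi_e(\ell')\mid v]\le\xi
\qquad\text{for every left vertex $v$ and all $\ell\ne\ell'$ in $R$.}
\]
The following consequence of the PCP theorem and parallel repetition \cite{R98} is due to Khot.

\begin{theorem}[\cite{K02b}; see also \cite{W13}]\label{thm:LC}
For every $\xi>0$ there are label sets $R,L$ and a polynomial-time reduction from 3-SAT to $\xi$-smooth games with these label sets. Satisfiable formulas are mapped to games of value $1$, and unsatisfiable formulas to games of value at most $\xi$.
\end{theorem}

We apply this theorem twice to the same formula. With parameter $\xi_0=10^{-14}$ we obtain a game~$\Psi$ with label sets $R_0,L_0$. With a much smaller parameter $\xi$, chosen last, we obtain a game~$\Phi$ with label sets $R,L$.

\section{A four-query verifier}\label{S-con}

\subsection{The predicate and the local distributions}

The predicate $P$ takes a sign $x\in\{\pm1\}$ and three bits $y,z,w$. It holds if
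\[
x=+1\text{ and }yzw\in\{000,111\},\qquad\text{or}\qquad
x=-1\text{ and }yzw\in\{100,010,001,101,011\}.
\]
In other words, $x$ says whether the three bits are equal, and $yzw\ne110$.

Let $0<\eps\le\frac1{10}$ be a rational constant, fixed in Section~\ref{S-lemmas}, and let
\[
p=\frac{1-\eps}2,\qquad q=\frac{1+\eps}2,\qquad r=\frac{1-3\eps}4 .
\]
Let $\mu$ be the distribution on $\{0,1\}$ with $\mu(1)=p$. Let $\nu$ be the distribution on $\{0,1\}^2$ with $\nu(00)=\nu(01)=\nu(10)=q/2$ and $\nu(11)=r$. Both marginals of $\nu$ are $\mu$.

Table~\ref{T-gadgets} defines three \emph{gadgets}. A gadget acts on a \emph{group} of one or two labels. Given a sign~$x$, it produces a random triple $(y,z,w)$. Each of $y,z,w$ has one bit for every label of the group, except that in \textsc{Merge} the two labels share a single bit of $w$. The \emph{sign of a label} is $x$ for the first or only label of the group, and $-x$ for the second label.

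\begin{table}[t]
\centering
\begin{tabular}{cccc@{\qquad}c}
\multicolumn{5}{c}{\textsc{Single}}\\
\toprule
$x$&$y$&$z$&$w$&Probability\\
\midrule
$+1$&0&0&0&$q$\\
$+1$&1&1&1&$p$\\
\midrule
$-1$&1&0&0&$p$\\
$-1$&0&1&1&$p-\eps$\\
$-1$&0&1&0&$\eps$\\
$-1$&0&0&1&$\eps$\\
\bottomrule
\end{tabular}
\hspace{2cm}
\begin{tabular}{ccc@{\qquad}c}
\multicolumn{4}{c}{\textsc{Merge}, $x=+1$}\\
\toprule
$y_1y_2$&$z_1z_2$&$w$&Probability\\
\midrule
00&01&0&$q/2$\\
01&00&0&$q/2$\\
10&11&1&$r$\\
11&10&1&$r$\\
10&10&1&$\eps$\\
\bottomrule
\end{tabular}

\bigskip
\begin{minipage}{0.9\textwidth}
\textsc{Pair}, $x=+1$. Draw $y_1=z_1=w_1$ from $\mu$. Independently, let $(y_2,z_2)$ be $(1,0)$, $(0,1)$ or $(0,0)$ with probabilities $p$, $p$ and $\eps$. In the last case let $w_2=1$. Otherwise, let $w_2=1$ with probability $\frac{1/2-\eps}{1-\eps}$ if $w_1=0$, and with probability $\frac{r/p-\eps}{1-\eps}$ if $w_1=1$.
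\end{minipage}
\caption{The three gadgets. For \textsc{Pair} and \textsc{Merge}, the distribution for $x=-1$ is obtained by exchanging the two labels.}\label{T-gadgets}
\end{table}

\begin{lemma}\label{L-gadgets}
The gadgets have the following properties.
\begin{enumerate}
\item[(a)] For either value of $x$, the marginals of $(y,z,w)$ are $(\mu,\mu,\mu)$ in \textsc{Single}, $(\mu^2,\mu^2,\nu)$ in \textsc{Pair}, and $(\nu,\nu,\mu)$ in \textsc{Merge}.
\item[(b)] The sign of each label and its three bits satisfy $P$. In particular, its $y$-bit and $z$-bit are both~$1$ if and only if its sign is $+1$ and its $w$-bit is $1$.
\item[(c)] Let $(s,s')$ be one of $(y,z)$, $(y,w)$, $(z,w)$. Consider the Markov chain that samples $s'$ given $s$ under $x=+1$, and then samples a new $s$ given $s'$ under $x=-1$. This chain is irreducible and aperiodic.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) are read off the table, using $2p+\eps=1$, $2r+\eps=p$ and $r+\eps=q/2$.

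By (a), each chain in (c) has a stationary distribution of full support. In all cases but one, the all-zero state can be reached from every state in exactly two steps, which proves the claim. The exception is $(y,z)$ in \textsc{Merge}. That chain contains the cycles $00\to11\to00$ and $00\to01\to10\to00$, which have coprime lengths and cover all the states.
\end{proof}

\subsection{Sites and links}

We next turn $\Psi$ into a collection of sites joined by links. A \emph{site} $a$ has a label set $\Sigma_a$ in which at most one pair of labels is marked. It is \emph{plain} if no pair is marked. Let $\nu_a$ be the distribution on $\{0,1\}^{\Sigma_a}$ that uses $\nu$ on the marked pair and, independently, $\mu$ on every other label.

A \emph{link} $t$ from a site $a$ to a site $b$ has a map $\varphi_t:\Sigma_a\to\Sigma_b$ and a partition $\cB_t$ of $\Sigma_a$ into groups, each with a gadget. There are three types of links.
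\begin{itemize}
\item In a \emph{loop}, $a=b$ is plain and $\varphi_t$ is the identity.
\item In a \emph{pairing link}, $a$ is plain, $b$ has the same labels with one pair marked, and $\varphi_t$ is the identity. This pair is a group with the gadget \textsc{Pair}.
\item In a \emph{merging link}, $a$ has a marked pair, $b$ is the plain site obtained by identifying these two labels, and $\varphi_t$ is the quotient map. This pair is a group with the gadget \textsc{Merge}.
\end{itemize}
Every other label forms a group by itself, with the gadget \textsc{Single}. If we run the gadgets of a link independently, with arbitrary signs, then Lemma~\ref{L-gadgets}(a) gives $y\sim\nu_a$, $z\sim\nu_a$ and $w\sim\nu_b$.

Two independent random edges $e=(c,d)$ and $e'=(c',d')$ of $\Psi$ define a random \emph{path} of three plain sites
\[
a_1=(c,c'),\qquad a_2=(d,c'),\qquad a_3=(d,d').
\]
Their label sets are $R_0\times R_0$, $L_0\times R_0$ and $L_0\times L_0$, and the path carries the maps $\varphi_1=\pi_e\times\mathrm{id}$ and $\varphi_2=\mathrm{id}\times\pi_{e'}$. For $i=1,2$, the triples $(a_i,a_{i+1},\varphi_i)$ form a game $\Psi_i$. It is $\xi_0$-smooth. Its value is at most that of $\Psi$, as is seen by fixing the component that does not change.

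For each path and each $i\in\{1,2\}$ we join $a_i$ to $a_{i+1}$ by a \emph{chain} of links through new sites. As long as two labels have the same image under $\varphi_i$, we mark two such labels by a pairing link and then identify them by a merging link. At the end the labels are the fibers of $\varphi_i$, which we identify with the labels of $a_{i+1}$. We also place loops at $a_1$ and $a_2$. Every path thus has
\[
N=2(|R_0|^2-|L_0|^2)+2
\]
links. A \emph{random link} is a uniformly chosen link of a random path.

\subsection{The two tests}

For every left vertex $v$ of $\Phi$ and every site $a$, the proof contains a table
\[
g_{v,a}:\{0,1\}^{R\times\Sigma_a}\to\{0,1\}.
\]
Its domain carries the product distribution $\nu_a^R$. For every right vertex $u$ of $\Phi$ and every link $t$, the proof contains a table
\[
f_{u,t}:\{\pm1\}^{L\times\cB_t}\to\{\pm1\}.
\]
Only one entry is stored for each pair $\pm x$, so that $f_{u,t}(-x)=-f_{u,t}(x)$. The tables $g_{v,a}$ are unrestricted.

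\paragraph{The link test.} Choose a random link $t$, say from $a$ to $b$, a random edge $e=(v,u)$ of $\Phi$, and a uniform $x\in\{\pm1\}^{L\times\cB_t}$. Independently for each $(\ell,\beta)\in R\times\cB_t$, run the gadget of $\beta$ with sign $x_{\pi_e(\ell),\beta}$. This produces strings $y,z,w$. Accept if
\[
P\bigl(f_{u,t}(x),\,g_{v,a}(y),\,g_{v,a}(z),\,g_{v,b}(w)\bigr)\quad\text{holds.}
\]

\paragraph{The site test.} Choose a random left vertex $v$ of $\Phi$, a random path, and a uniform $a\in\{a_1,a_2,a_3\}$. Produce $y,z,w$ by running \textsc{Single} with sign $-1$, independently for each element of $R\times\Sigma_a$. Accept if $g_{v,a}(y)$, $g_{v,a}(z)$ and $g_{v,a}(w)$ are not all equal.

\medskip
The verifier runs the site test with probability $\kappa$, a constant fixed in Section~\ref{S-end}, and runs the link test otherwise. It reads at most four bits, non-adaptively. There are polynomially many tables, each of constant size, so the corresponding MAX 4-CSP instance can be computed in polynomial time. Its rational weights can be sampled with $O(\log n)$ coins, up to an arbitrarily small error and without leaving their support.

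\begin{lemma}\label{L-complete}
If the formula is satisfiable, then some proof is accepted with probability $1$.
\end{lemma}

\begin{proof}
A labeling that satisfies all edges of $\Psi$ gives every site $a$ a label $\sigma_a$, with $\varphi_t(\sigma_a)=\sigma_b$ for every link $t$ from $a$ to $b$. Let $(\ell_v,\ell_u)$ be a labeling that satisfies all edges of $\Phi$. Put $g_{v,a}(y)=y_{\ell_v,\sigma_a}$. For a link $t$ leaving $a$, let $\beta$ be the group of $\sigma_a$. Put $f_{u,t}(x)=-x_{\ell_u,\beta}$ if $\sigma_a$ is the second label of $\beta$, and $f_{u,t}(x)=x_{\ell_u,\beta}$ otherwise. Both tests accept by Lemma~\ref{L-gadgets}(b).
\end{proof}

\section{Analysis of the soundness}\label{S-sound}

Assume now that the formula is unsatisfiable, and fix a proof. We write $o(1)$ for a quantity that tends to $0$ as $\xi\to0$ while all the other constants stay fixed. All such bounds are uniform over formulas, proofs and links.

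\subsection{Three analytic lemmas}\label{S-lemmas}

Fix a link $t$ from $a$ to $b$, and abbreviate $f_u=f_{u,t}$. We call the elements of $I=R\times\cB_t$ \emph{positions}. For an edge $e$ of $\Phi$ write $\pi=\pi_e\times\mathrm{id}:I\to L\times\cB_t$. The link test runs one gadget at each position, with sign vector $x\circ\pi\in\{\pm1\}^I$.

The first two lemmas say that $f_u(x)$ is almost uncorrelated with the other answers, and that $x\circ\pi$ may be replaced by independent signs.

\begin{lemma}\label{L-poly}
Fix constants $k,K$. For each $v$, let $H_v:\{\pm1\}^I\to\mathbb R$ be a polynomial of degree at most~$k$ with $\sum_U|\widehat H_v(U)|\le K$. Then
\[
\E[f_u(x)H_v(x\circ\pi)]=o(1),\qquad
\E[H_v(x\circ\pi)]=\E_v[\widehat H_v(\emptyset)]+o(1).
\]
\end{lemma}

\begin{lemma}\label{L-products}
Let $F$ be a product of at most two of the answers $g_{v,a}(y)$, $g_{v,a}(z)$, $g_{v,b}(w)$. If $t$ is a loop, $F$ may also be the product of all three. Then
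\[
\E[f_u(x)F]=o(1),\qquad \E[F]=\E^*[F]+o(1),
\]
where $\E^*$ is the expectation when the signs of all positions are uniform and independent.
\end{lemma}

For a $\{0,1\}$-valued table $g$ and a set $J$ of its input bits, define the \emph{defect}
\[
\df(g,J)=\Pr[\,y_J=\one,\ g(y)=0\,].
\]
It is small when the conjunction of the bits in $J$ almost implies $g$. The set $J$ may be empty. For $g:\{0,1\}^n\to\{0,1\}$, with the distribution $\mu^n$, let
\[
\rej(g)=\Pr[\,g(y)=1,\ g(z)\ne g(w)\,],
\]
where $(y,z,w)$ comes from $n$ independent copies of \textsc{Single} with uniform independent signs.

\begin{lemma}\label{L-and}
For every $\eta>0$ and every sufficiently small $\eps>0$ there is $\delta>0$, independent of $n$, with the following property. If $\E g\ge\frac1{100}$ and $\rej(g)\le\delta$, then $\df(g,J)\le\eta$ for some $J$ with $|J|\le6$.
\end{lemma}

Lemma~\ref{L-and} is related to results on AND testing and approximate polymorphisms \cite{FLMM20,AF26}; we give a direct proof. We fix $\eta=10^{-8}2^{-8N}$, and then fix rational $\eps$ and $\delta$ as in the lemma. Note that $N$ does not depend on $\eps$.

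\subsection{The link test}

Define the \emph{penalty} of the link $t$ by
\[
\pen(t)=\Pr[\,g_{v,a}(y)=g_{v,a}(z)=1,\ g_{v,b}(w)=0,\ f_u(x)=-1\,].
\]

\begin{lemma}\label{L-link}
Given $t$, the link test accepts with probability $\frac12-\pen(t)+o(1)$. If $t$ is a loop at $a$, then $\E_v\rej(g_{v,a})=4\pen(t)+o(1)$.
\end{lemma}

\begin{proof}
Let $Y,Z,W$ be the three answers of the $g$-tables, and let
\[
D=1-2(Y+Z+W)+2(YZ+YW+ZW).
\]
Then $D=1$ if the answers are equal and $D=-1$ otherwise. The test accepts exactly when $f_u(x)=D$ and $(Y,Z,W)\ne(1,1,0)$. This has probability $\frac12+\frac12\E[f_u(x)D]-\pen(t)$, and the middle term is $o(1)$ by Lemma~\ref{L-products}.

For a loop, the same lemma gives
\[
\pen(t)=\tfrac12\E[YZ(1-W)(1-f_u(x))]=\tfrac12\E^*[YZ(1-W)]+o(1).
\]
Since \textsc{Single} is symmetric in $z$ and $w$, we have $\E^*[YZ(1-W)]=\frac12\E_v\rej(g_{v,a})$.
\end{proof}

A link with small penalty carries conjunctions from its source to its target. We let maps between label sets act on $R\times\Sigma_a$ through the second component.

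\begin{lemma}\label{L-propagate}
Let $V_0$ be a set of left vertices of $\Phi$. For $v\in V_0$, let $J_v\subseteq R\times\Sigma_a$ consist of at most six bits, lying in distinct positions. Then
\[
\E_v\bigl[1_{V_0}\df(g_{v,b},\varphi_t(J_v))\bigr]
\le 2^8\,\E_v\bigl[1_{V_0}\df(g_{v,a},J_v)\bigr]+2^7\pen(t)+o(1).
\]
\end{lemma}

\begin{proof}
Let $d_v=\df(g_{v,b},\varphi_t(J_v))$. Consider the event
\[
\cE=\{\,v\in V_0,\ \ y_{J_v}=z_{J_v}=\one,\ \ g_{v,b}(w)=0,\ \ f_u(x)=-1\,\}.
\]
On $\cE$, either $g_{v,a}(y)=0$, or $g_{v,a}(z)=0$, or the penalty event occurs. Hence
\[
\Pr[\cE]\le2\,\E_v[1_{V_0}\df(g_{v,a},J_v)]+\pen(t).
\]
By Lemma~\ref{L-gadgets}(b), we have $y_{J_v}=z_{J_v}=\one$ if and only if all bits of $J_v$ have sign $+1$ and $w$ equals $1$ on $\varphi_t(J_v)$. The first condition prescribes the signs of $|J_v|$ distinct positions. Its indicator $A_v$ is a polynomial of degree at most $6$, with Fourier $\ell_1$-norm $1$ and mean $2^{-|J_v|}$. By Lemma~\ref{L-gadgets}(a), $w$ is independent of $e$ and $x$. Applying Lemma~\ref{L-poly} to $H_v=1_{V_0}d_vA_v$, we get
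\[
\Pr[\cE]=\tfrac12\E\bigl[H_v(x\circ\pi)(1-f_u(x))\bigr]\ge2^{-7}\,\E_v[1_{V_0}d_v]-o(1).\qedhere
\]
\end{proof}

\subsection{The site test}\label{S-end}

Let $\Delta$ be the expected penalty of a random link. The expected sum of the penalties along a random path is then $N\Delta$. Call a table $g$ \emph{small} if $\E g<\frac1{100}$ and \emph{large} if $\E g>\frac{99}{100}$. Let
\[
C=4N/\delta+10^5\,2^{8N}N .
\]

\begin{lemma}\label{L-layers}
For $i=1,2$, a random $v$ and a random path,
\[
\Pr[\,g_{v,a_i}\text{ is not small and }g_{v,a_{i+1}}\text{ is not large}\,]\le\tfrac1{100}+C\Delta+o(1).
\]
\end{lemma}

\begin{proof}
Write $a=a_i$ and $b=a_{i+1}$. Call $(v,a)$ \emph{structured} if $\df(g_{v,a},J)\le\eta$ for some $J$ with $|J|\le6$. Fix one such set $J=J(v,a)$, depending only on $v$ and $a$. By Lemmas~\ref{L-and} and~\ref{L-link} and Markov's inequality,
\begin{equation}\label{e1}
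\Pr[\,g_{v,a}\text{ is not small and }(v,a)\text{ is not structured}\,]\le4N\Delta/\delta+o(1).
\end{equation}
Let $\cG$ be the event that $(v,a)$ is structured and $\varphi_i$ is injective on $J$. As $\Psi_i$ is $\xi_0$-smooth,
\begin{equation}\label{e2}
\Pr[\,(v,a)\text{ is structured and }\cG\text{ fails}\,]\le15\xi_0 .
\end{equation}
Let $K=\varphi_i(J)$ on $\cG$, and $K=\emptyset$ otherwise. Two labels are in the same group of a link of the chain from $a$ to $b$ only if they have the same image in $\Sigma_b$. Thus, on $\cG$, the images of the bits of $J$ lie in distinct positions at every link of the chain. We apply Lemma~\ref{L-propagate} to these links in turn, and average over paths. This gives
\begin{equation}\label{e3}
\E[1_\cG\df(g_{v,b},K)]\le2^{8N}(\eta+N\Delta)+o(1).
\end{equation}

Let $K'$ be an independent copy of $K$ given $(v,b)$. We claim that
\begin{equation}\label{e4}
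\Pr[K\cap K'\ne\emptyset]\le36\xi_0 .
\end{equation}
Indeed, fix $v$. Label each $a$ by the second component of a random element of $J(v,a)$. For each $b$, sample $K'$ and label $b$ by the second component of a random element of $K'$. Use arbitrary labels when these sets are undefined or empty. The expected fraction of satisfied edges of $\Psi_i$ is at least $\frac1{36}\Pr[K\cap K'\ne\emptyset\mid v]$, and it is at most $\xi_0$.

Now fix $(v,b)$ and consider the following function of $w\sim\nu_b^R$:
\[
\omega(w)=\E\bigl[\,1_\cG\,p^{-|K|}\,1_{\{w_K=\one\}}\bigm| v,b\,\bigr].
\]
The site $b$ is plain, so the bits of $w$ are independent. Hence $\E_w\omega=\Pr[\cG\mid v,b]$. Two of the normalized indicators have covariance $0$ if their sets are disjoint, and covariance at most $p^{-6}\le3^6$ otherwise. So $\Var\omega\le3^6\Pr[K\cap K'\ne\emptyset\mid v,b]$. By Cauchy--Schwarz,
\begin{align*}
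\Pr[\cG\mid v,b]\,(1-\E g_{v,b})
&\le\E_w[\omega\,(1-g_{v,b})]+\sqrt{\Var\omega}\\
&\le3^6\,\E[1_\cG\df(g_{v,b},K)\mid v,b]+27\sqrt{\Pr[K\cap K'\ne\emptyset\mid v,b]}.
\end{align*}
Averaging over $(v,b)$ and using \eqref{e3} and \eqref{e4}, we obtain
\begin{equation}\label{e5}
\Pr[\,\cG\text{ holds and }g_{v,b}\text{ is not large}\,]\le10^5\,2^{8N}(\eta+N\Delta)+16200\sqrt{\xi_0}+o(1).
\end{equation}
The lemma follows by adding \eqref{e1}, \eqref{e2} and \eqref{e5}, since $15\xi_0+10^52^{8N}\eta+16200\sqrt{\xi_0}<\frac1{100}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Completeness is Lemma~\ref{L-complete}. For soundness, suppose that neither of the two events in Lemma~\ref{L-layers} occurs. Then, among $g_{v,a_1},g_{v,a_2},g_{v,a_3}$, every table that comes after a non-small table is large. So at most one of the three is neither small nor large.

Each query of the site test has the distribution $\nu_a^R$, so this test accepts a small or large table with probability at most $\frac3{100}$. Its overall acceptance probability is therefore at most
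\[
\tfrac13+\tfrac3{100}+2\left(\tfrac1{100}+C\Delta\right)+o(1)\le\tfrac25+2C\Delta+o(1).
\]
Let $\kappa=1/(1+2C)$. By Lemma~\ref{L-link}, the verifier accepts with probability at most
\[
(1-\kappa)\left(\tfrac12-\Delta\right)+\kappa\left(\tfrac25+2C\Delta\right)+o(1)=\tfrac12-\tfrac{\kappa}{10}+o(1).
\]
The constant $\kappa$ does not depend on $\xi$. Choosing $\xi$ small enough proves the theorem with $\gamma=\kappa/20$.
\end{proof}

\section{A larger gap, assuming UGC}\label{S-UGC}

The basic SDP relaxation of a Boolean CSP has a unit vector $\mathbf v_0$ and a unit vector for each variable; negating a literal negates its vector. Each constraint has a local distribution on its assignments. Under it, a literal with vector $\mathbf v$ is true with probability $(1-\mathbf v_0\cdot\mathbf v)/2$, and literals with vectors $\mathbf v,\mathbf v'$ differ with probability $(1-\mathbf v\cdot\mathbf v')/2$. The objective is the probability that a random constraint is satisfied by its local distribution.

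Raghavendra \cite{R08} proved the following, assuming UGC. If some instance of a CSP has SDP value~$c$ and value at most $s$, then for every $\eps>0$ it is $\mathsf{NP}$-hard to distinguish instances of this CSP of value at least $c-\eps$ from instances of value at most $s+\eps$.

We combine a local distribution of Halperin and Zwick \cite{HZ01}, the case $b=0$ of the last distribution in \cite[Section~3]{BHPZ26}, with the vectors and the moment argument that Brakensiek, Huang, Potechin and Zwick \cite{BHPZ21} used for MAX NAE-SAT.

\begin{proof}[Proof of Theorem~\ref{thm:ugc}]
For every set $\{s,s',s''\}$ of three signed standard basis vectors of $\mathbb R^n$ with distinct indices, introduce a literal with vector $(s+s'+s'')/\sqrt3$. Opposite sets give complementary literals. Let $\mathbf v_0$ be orthogonal to $\mathbb R^n$. To generate a constraint, choose random signed basis vectors $s_0,\dots,s_8$ with distinct indices. Require that either exactly one or all four of the literals $\{s_0,s_{2i-1},s_{2i}\}$, $1\le i\le4$, are true.

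The four vectors have pairwise inner products $\frac13$. Give probability $\frac13$ to $1111$, and probability $\frac16$ to each assignment with exactly one true literal. Each literal is true with probability $\frac12$, and any two differ with probability $\frac13$. The SDP value is therefore $1$.

An assignment is an odd symmetric function $A(s,s',s'')\in\{\pm1\}$, where $+1$ means true. At a cost of $O(1/n)$ we may choose $s_0,\dots,s_8$ independently. On triples with a repeated index we put $A=0$ and treat the literal as a fresh fair coin. Let $h(s)=\E_{s',s''}A(s,s',s'')$, an odd function. Given $s_0$, the four literals are independent, and each is true with probability $\tau=(1+h(s_0))/2$. As $\tau$ and $1-\tau$ have the same distribution, the constraint is satisfied with probability
\[
\E[4\tau(1-\tau)^3+\tau^4]=\tfrac12\E[1-6\tau^2(1-\tau)^2]=\tfrac12-\tfrac3{16}\E[(1-h^2)^2].
\]
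The functions $h(s),h(s'),h(s'')$ are projections of $A$ onto mutually orthogonal subspaces, so $\E h^2\le\frac13$. By Jensen's inequality, the value of the instance is at most $\frac12-\frac3{16}\cdot\frac49+O(1/n)=\frac5{12}+O(1/n)$.
\end{proof}

\section{Concluding remarks}

Four non-adaptive queries suffice for perfect completeness and soundness below $\frac12$, and three do not unless $\mathsf P=\mathsf{NP}$. We have not determined the optimal soundness of four-query verifiers. In particular, our arguments do not show whether the bound $\frac5{12}$ of Theorem~\ref{thm:ugc} can be reached with perfect completeness.

\appendix
\section{Proofs of the analytic lemmas}\label{A}

We use standard facts about Fourier and Efron--Stein decompositions; see \cite{OD14}. Functions on $(\{0,1\}^n,\mu^n)$ are expanded in the orthonormal basis $\chi_S(y)=\prod_{j\in S}\chi(y_j)$, where $\chi(y)=(y-p)/\sqrt{pq}$. By smoothness, given $v$, the map $\pi$ is injective on any fixed set of at most $k$ positions, except with probability at most $k^2\xi$.

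\subsection{Proof of Lemma~\ref{L-poly}}

If $\pi$ is injective on $U$, then the monomial of $U$ evaluated at $x\circ\pi$ is the monomial of $\pi(U)$ evaluated at $x$. For $U\ne\emptyset$ it has mean $0$. So the second statement holds with error at most $Kk^2\xi$.

As $f_u$ is odd, $\widehat f_u(\emptyset)=0$. By Cauchy--Schwarz,
\[
\bigl|\E[f_u(x)H_v(x\circ\pi)]\bigr|
\le Kk^2\xi+\E_e\sum_{U\ne\emptyset}|\widehat H_v(U)|\,|\widehat f_u(\pi(U))|
\le Kk^2\xi+K\sqrt\alpha,
\]
where $\alpha=\E_e\sum_{U\ne\emptyset}K^{-1}|\widehat H_v(U)|\,\widehat f_u(\pi(U))^2$.

Let each $v$ choose a nonempty set $U$ with probability $|\widehat H_v(U)|/K$, and take the first component of a random element of $U$ as its label. With the remaining probability it takes an arbitrary label. Let each $u$ choose a set $U'$ with probability $\widehat f_u(U')^2$, and take the first component of a random element of $U'$. If $U'=\pi(U)$, the edge is satisfied with probability at least $1/k$. Since $\Phi$ has value at most $\xi$, we get $\alpha\le k\xi$.\qed

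\subsection{Proof of Lemma~\ref{L-products}}

For $s\in\{\pm1\}^I$, let $G_v(s)$ be the expectation of $F$ when the gadgets are run with signs $s$. For every $k$ we construct a polynomial $H_v$ whose degree and Fourier $\ell_1$-norm are bounded in terms of $k$ alone, and such that
\begin{equation}\label{e-approx}
\E|G_v(x\circ\pi)-H_v(x\circ\pi)|\le c_k+o(1),\qquad \E_s|G_v(s)-H_v(s)|\le c_k .
\end{equation}
Here $c_k$ depends only on $k$ and $\eps$, and tends to $0$ as $k\to\infty$. The lemma then follows from Lemma~\ref{L-poly}, by letting first $\xi\to0$ and then $k\to\infty$. We prove the first bound in \eqref{e-approx}. The second is the same computation with $\pi$ replaced by the identity. If $F$ has at most one factor, then $G_v$ is constant by Lemma~\ref{L-gadgets}(a), and we take $H_v=G_v$.

\paragraph{Two factors.} Consider one gadget and the two queries that appear in $F$. Let $T_+$ and $T_-$ be the conditional expectation operators, under the two signs, from mean-zero functions of the second query to mean-zero functions of the first. By Lemma~\ref{L-gadgets}(a), they are contractions between the same two spaces. By Lemma~\ref{L-gadgets}(c), the operator $Q=T_+T_-^*$ satisfies $\|Q^m\|\le\frac12$ for some $m$ depending only on $\eps$. We claim that
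\begin{equation}\label{e-gap}
\left\|\tfrac12\left(T_+^{\otimes n}+T_-^{\otimes n}\right)\right\|\le\lambda:=\sqrt{1-\tfrac1{16m^2}}\qquad\text{for every }n\ge1 .
\end{equation}
Let $\psi$ be a unit vector, and let $\lambda'$ be the norm of its image under the adjoint of this operator. Expanding the square gives $\langle\psi,Q^{\otimes n}\psi\rangle\ge2\lambda'^2-1$, so $\|\psi-Q^{\otimes n}\psi\|\le2\sqrt{1-\lambda'^2}$. Since $Q^{\otimes n}$ is a contraction,
\[
\tfrac12\le\|\psi-(Q^m)^{\otimes n}\psi\|\le2m\sqrt{1-\lambda'^2},
\]
which proves \eqref{e-gap}.

Let $g=\sum_{S\subseteq I}g_S$ and $h=\sum_{S\subseteq I}h_S$ be the Efron--Stein decompositions, with respect to positions, of the two tables in $F$. Then
\[
G_v=\sum_SG_S,\qquad G_S(s)=\Bigl\langle g_S,\ \bigotimes_{j\in S}T_{j,s_j}\,h_S\Bigr\rangle,
\]
where $T_{j,\pm}$ are the operators of the gadget at position $j$. The function $G_S$ depends only on the signs in $S$ and is bounded by $\|g_S\|\|h_S\|$. Moreover, $\sum_S\|g_S\|\|h_S\|\le1$. Thus $H_v=\sum_{|S|\le k}G_S$ has degree at most $k$ and Fourier $\ell_1$-norm at most $2^k$.

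All positions in a fiber of $\pi$ use the same gadget and the same sign, and different fibers have independent signs. Hence $\E_x[G_S(x\circ\pi)^2]=\langle g_S\otimes g_S,\,T(h_S\otimes h_S)\rangle$, where $T$ is a tensor product of $|\pi(S)|$ operators of the form \eqref{e-gap}. It follows that
\[
\E_x|G_S(x\circ\pi)|\le\lambda^{|\pi(S)|/2}\|g_S\|\|h_S\| .
\]
If $|S|>k$, then $|\pi(S)|\ge k$ except with probability at most $k^2\xi$. The error in \eqref{e-approx} is therefore at most $\lambda^{k/2}+k^2\xi$.

\paragraph{Three factors in a loop.} Now every gadget is \textsc{Single}, and $F=g(y)g(z)g(w)$. Split $g=g^{\le k}+g^{>k}$ by Fourier degree, and let
\[
H_v(s)=\E[\,g(y)\,g^{\le k}(z)\,g^{\le k}(w)\mid s\,].
\]
In one gadget, let $\rho_\pm$ be the second moment of $\E[\chi(z)\mid y,w]$ under the sign $\pm1$. Then $\rho_+=1$. Also $\rho_-<1$, since under the sign $-1$ the bit $z$ is not determined when $(y,w)=(0,1)$. These conditional expectations have mean zero and are independent across positions, so
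\[
\bigl\|\E[g^{>k}(z)\mid y,w,s]\bigr\|_2^2=\sum_{|S|>k}\widehat g(S)^2\prod_{j\in S}\rho_{s_j}
\qquad\text{for each fixed }s.
\]
For $s=x\circ\pi$, the product has expectation at most $(\frac{1+\rho_-}2)^{|\pi(S)|}$ over $x$. The same holds with $z$ and $w$ exchanged. We replace first $g(z)$ and then $g(w)$ by its truncation. In each step the product of the other two factors has $L^2$-norm at most $1$. By Cauchy--Schwarz, the error in \eqref{e-approx} is at most $2\bigl((\frac{1+\rho_-}2)^k+k^2\xi\bigr)^{1/2}$.

It remains to bound the degree and the norm of
\[
H_v(s)=\sum_{S_1}\ \sum_{|S_2|,|S_3|\le k}\widehat g(S_1)\widehat g(S_2)\widehat g(S_3)\,
\E[\chi_{S_1}(y)\chi_{S_2}(z)\chi_{S_3}(w)\mid s].
\]
A term vanishes if some position lies in exactly one of the three sets. In every other term, $|S_1|\le2k$, and the expectation depends on at most $2k$ signs and is bounded by $2^{4k}$, since $|\chi|\le2$. For such a term there are disjoint sets $E,U_1,U_2,U_3$ with
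\[
S_1=E\cup U_2\cup U_3,\qquad S_2=E\cup U_1\cup U_3,\qquad S_3=E\cup U_1\cup U_2 .
\]
Define a symmetric matrix $M_E$ by $M_E(U,U')=|\widehat g(E\cup U\cup U')|$ if $E,U,U'$ are disjoint and have total size at most $2k$, and $M_E(U,U')=0$ otherwise. The sum of $|\widehat g(S_1)\widehat g(S_2)\widehat g(S_3)|$ over the nonvanishing terms is at most
\[
\sum_E\operatorname{tr}(M_E^3)\le\sum_E\|M_E\|_{\mathrm F}^3\le\Bigl(\sum_E\|M_E\|_{\mathrm F}^2\Bigr)^{3/2}\le\bigl(3^{2k}\bigr)^{3/2},
\]
where $\|\cdot\|_{\mathrm F}$ is the Frobenius norm. Thus $H_v$ has degree at most $2k$, and its Fourier $\ell_1$-norm is bounded in terms of $k$.\qed

\subsection{Proof of Lemma~\ref{L-and}}

Let $\theta=10^{-4}$ and $J=\{j:\E[g\mid y_j=0]\le\theta\}$. If $J$ contained seven elements, we would have $\E g\le2^{-7}+7\theta<\frac1{100}$. So $|J|\le6$, and $\Pr[g=1\mid y_J=\one]\ge\E g-6\theta\ge\frac1{200}$. Suppose that $\df(g,J)>\eta$. The contribution of the event $y_J=\one$ then shows that
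\[
V:=\E\Var(g\mid y_J)\ge\eta/200 .
\]
We derive from this a positive lower bound on $\rej(g)$ that depends only on $\eta$ and $\eps$.

Let $M=\{j:z_j\ne w_j\}$. It contains each coordinate independently with probability $\eps$. Let $\cE$ be the event $M\cap J=\emptyset$, and put
\[
a(M)=\E[g(y)\mid M],\qquad b(M)=\Pr[g(z)\ne g(w)\mid M],\qquad B=\E[1_\cE\,b(M)].
\]
Given $M$, the coordinates are independent. For $j\in M$ we have $y_j=0$. For $j\notin M$ we have $z_j=w_j$, and by Table~\ref{T-gadgets} the correlation of $y_j$ and $z_j$ is $\eps/\sqrt{1-2\eps}\le2\eps$. Maximal correlation tensorizes, so given $M$, any function of $y$ and any function of $(z,w)$ have correlation at most $2\eps$ in absolute value. Hence
\[
\Pr[g(y)=1,\ g(z)\ne g(w)\mid M]\ge a(M)b(M)-\eps\sqrt{b(M)} .
\]
Integrating over $\cE$ gives
\begin{equation}\label{e-rej}
\rej(g)\ge\tfrac\theta2\Bigl(B-\Pr\bigl[\cE,\ a(M)<\tfrac\theta2\bigr]\Bigr)-\eps\sqrt B .
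\end{equation}

We first bound $B$ from below. For each $s\in\{0,1\}^J$ we have $\Pr[z_J=w_J=s]\ge2^{-6}\mu^J(s)$. Each pair $(z_j,w_j)$ has marginals $\mu$ and correlation $\rho=1-\frac{\eps}{2pq}\in[0,1-2\eps]$. If $h$ is the restriction of $g$ to $y_J=s$, then
\[
\Pr[h(z)\ne h(w)]=2\sum_S\widehat h(S)^2(1-\rho^{|S|})\ge4\eps\Var h .
\]
Therefore
\begin{equation}\label{e-B}
B\ge\eps V/16\ge\eps\eta/3200 .
\end{equation}

We next show that $a(M)$ is rarely small on $\cE$. We have $a(M)=\sum_S\widehat g(S)\prod_{j\in S}\zeta_j$, where $\zeta_j=\E[\chi(y_j)\mid M]$ equals $\chi(0)$ for $j\in M$ and $-\frac{\eps}{1-\eps}\chi(0)$ for $j\notin M$. The $\zeta_j$ are independent, with $\E\zeta_j=0$, $\E\zeta_j^2\le\eps$ and $|\zeta_j|\le1$.

Let $\Lambda=\{j:|\widehat g(\{j\})|\ge\eps^{1/6}\}$, so that $|\Lambda|\le\eps^{-1/3}$. Write $a(M)=\E g+a_1+a_2+a_3$, where $a_1$ collects the linear terms in $\Lambda$, $a_2$ the other linear terms, and $a_3$ the terms of degree at least two. Then
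\[
\E a_3^2\le\eps^2,\qquad \E a_2^4\le3\eps^2+\eps^{4/3},\qquad \Pr[|M\cap\Lambda|\ge2]\le\eps^{4/3}.
\]
We have $\E g>\theta$, and $\E g+\widehat g(\{j\})\chi(0)=\E[g\mid y_j=0]>\theta$ for every $j\notin J$. So if $\cE$ holds and $|M\cap\Lambda|\le1$, then $\E g+a_1\ge\theta-2\eps^{2/3}\ge\frac34\theta$ for small $\eps$. In that case $a(M)<\frac\theta2$ forces $|a_2|>\frac\theta8$ or $|a_3|>\frac\theta8$. By Markov's inequality,
\[
\Pr\bigl[\cE,\ a(M)<\tfrac\theta2\bigr]=O(\eps^{4/3}),
\]
with an absolute implied constant.

If $\eps$ is small enough in terms of $\eta$, then by \eqref{e-B} this probability is at most $B/2$, and $\eps\sqrt B\le\theta B/8$. Now \eqref{e-rej} gives $\rej(g)\ge\theta B/8\ge\theta\eps\eta/25600$. Any smaller positive $\delta$ satisfies the lemma.\qed

\end{document}
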